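\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\xI}{x^{\mathrm{Ideal}}}

\begin{document}

\title{Robust Error Correction up to the Singleton Bound\\
by Convex Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A vector $x\in\R^n$ is encoded as $Ax\in\R^m$, an adversary overwrites
$k$ entries of the codeword, and all entries are perturbed by small
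noise. Cand\`es and Randall showed that convex programming recovers $x$
with an error proportional to the noise if $k$ is a small enough fraction
of $m$. Whatever the matrix, their decoders cannot go beyond about
$(m-n)/3$ errors, while the Singleton bound allows $(m-n)/2$.

We close this gap. Whenever $s=m-n-2k$ is positive, we give a coding
matrix and a decoder, made of $m$ second-order cone programs and one linear
program, whose error is at most the noise level times a function of $m/s$
alone. At every rate $R$, any fraction of errors below $(1-R)/2$ can thus
be corrected in polynomial time with a loss independent of the block
length. Conversely, no code and no decoder can keep the loss bounded if
$s/m\to0$. The codes come from Riemann surfaces glued along expander
graphs, and are fully explicit if errors are measured in $\ell_1$.
\end{abstract}

\section{Introduction}

We study error correction for real-valued data. A message $x\in\R^n$ is
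sent as the codeword $Ax$, where $A\in\R^{m\times n}$ has orthonormal
columns, and the receiver sees
\begin{equation}\label{eq:model}
y=Ax+e+z.
\end{equation}
The vector $e$ has at most $k$ nonzero entries, whose positions and sizes
are chosen by an adversary, and $z$ is a small perturbation of all the
entries. If $e$ were absent, least squares would return $\xI=x+A^*z$. We
say that a decoder has \emph{amplification} $\kappa$ if its output obeys
$\|\hat x-x\|_2\le\kappa\|z\|_2$ for all $x$, $e$ and $z$.

For $z=0$, Cand\`es and Tao \cite{CT} showed that minimizing
$\|y-A\tilde x\|_1$ corrects a constant fraction of errors. Cand\`es and
Randall \cite{CR} made this robust. Let $V$ be the range of $A$ and
$P_{V^\perp}$ the orthogonal projector onto its complement. Their main
theorem states that if $\|P_{V^\perp}z\|_2\le\eps$, a second-order cone
program (SOCP) returns $\hat x$ with
\begin{equation}\label{eq:CR}
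\|\hat x-x\|_2\le C\,\frac{\eps}{\sqrt{1-n/m}}+\|\xI-x\|_2 ,
\end{equation}
under a restricted isometry condition. A random $A$ meets that condition
when $k/m$ is below a small constant depending on the rate $n/m$.

How large can $k$ be? Even without noise one needs $2k\le m-n$, which is
the Singleton bound. The methods known to us that address this question
each give up something.
\begin{itemize}
\item \emph{Minimizing the $\ell_1$ norm is stable and efficient, but
corrects too few errors.} For random matrices its threshold is described
by the work of Donoho and Tanner \cite{DT}, and its stability by Xu and
Hassibi \cite{XH}. For Gaussian matrices the threshold stays below about
$0.239\,m$ even as the rate tends to zero \cite{DMT,KP}. Other matrices
cannot close the gap: by a theorem of McMullen and Shephard \cite{MS} and
an equivalence due to Donoho \cite{Don}, it never corrects more than
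$(m-n+1)/3$ errors when $2\le n\le m-3$. Both decoders of \cite{CR} reduce
to $\ell_1$ minimization when the noise level is zero.
\item \emph{Reed--Solomon codes over the reals reach the Singleton bound
efficiently} \cite{Wolf,AT}, \emph{but are unstable.} At a fixed rate they
involve exponentially ill-conditioned Vandermonde or Fourier submatrices;
see \cite{Barnett}.
\item \emph{Random codes are stable for every fraction below the Singleton
bound} \cite{Wang}, \emph{but no efficient decoder is known} in that range.
\end{itemize}
Optimal redundancy has been reached efficiently in other models: for errors
drawn from a known distribution \cite{DJM}, for nonnegative errors (with a
stability constant depending on the matrix) \cite{ZJ}, and over large finite
alphabets \cite{GI}. Roth's analog codes \cite{Roth} address a close
variant of \eqref{eq:model}; see \cite{JLHH} for recent sharp results on a
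single error.

This paper shows that nothing has to be given up. Throughout,
\[
s=m-n-2k
\]
is the distance to the Singleton bound. For every $s\ge1$ we construct a
code and an efficient decoder obeying a bound of the form \eqref{eq:CR},
with a constant that depends only on $m/s$. At rate $R$, the correctable
fraction is therefore any number below $(1-R)/2$, which is optimal. To our
knowledge, no earlier polynomial-time decoder approaches this fraction with
bounded amplification at any fixed rate $R\in(0,1)$.

Section \ref{sec:minimax} presents the decoder and the main theorem.
Section \ref{sec:explicit} removes the randomness from the construction,
and Section \ref{sec:limits} shows that bounded amplification is impossible
outside the range we cover. Proofs are in Section \ref{sec:proofs}.

\section{Decoding by Minimax Programming}
\label{sec:minimax}

Write $g\circ h$ for the entrywise product of two vectors. For a subspace
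$L\subset\R^m$, let $L^2$ be the span of all $g\circ h$ with $g,h\in L$. We
shall take $V$ orthogonal to $L^2$, so that the bilinear form
$\sum_jy_jg_jh_j$ on $L$ does not depend on the message. Given a radius
$K$, put
\[
\cK_i=\{g\in L:\ g_i=1,\ \|g\|_2\le K\}.
\]
The decoder first computes, for $i=1,\dots,m$,
\begin{equation}\label{eq:minimax}
\hat e_i=\min_{g\in\cK_i}\ \max_{h\in\cK_i}\ \sum_{j=1}^my_jg_jh_j ,
\end{equation}
with $\hat e_i=0$ if $\cK_i$ is empty. It then returns any solution
$\hat x$ of the linear program
\begin{equation}\label{eq:LP}
\min_{\tilde x\in\R^n}\ \|y-\hat e-A\tilde x\|_1 .
\end{equation}
The set $\cK_i$ is a Euclidean ball in an affine space. If $g^0$ is its
center, $R_i$ its radius and $P_i$ the orthogonal projector onto
$\{g\in L:g_i=0\}$, the inner maximum in \eqref{eq:minimax} equals
$\langle y\circ g,g^0\rangle+R_i\|P_i(y\circ g)\|_2$. Hence
\eqref{eq:minimax} is an SOCP. The decoder does not need to know the noise
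level. As in \cite{CR}, we work with exact real data and exact solutions;
the programs have polynomial size and can be solved to any prescribed
accuracy in polynomial time.

To see the idea, view \eqref{eq:minimax} as a game between two players.
Suppose some vector of $\cK_i$ vanishes at all the corrupted positions other
than $i$. Either player can choose it, and then the payoff is $e_i$ up to
noise, whatever the opponent does. So the value of the game is close to
$e_i$, although the corrupted positions are never identified. This
motivates the following notion.

\begin{definition}
A subspace $L\subset\R^m$ is a $(k,r,K)$-locator space if, for every set
$S$ of at most $k$ indices, all but at most $r$ indices
$i\in\{1,\dots,m\}$ admit a vector $g\in L$ with
\begin{equation}\label{eq:locator}
g_i=1,\qquad g_j=0\ \text{ for } j\in S\setminus\{i\},\qquad \|g\|_2\le K .
\end{equation}
\end{definition}

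The first step of the decoder thus leaves at most $r$ gross errors, and
\eqref{eq:LP} removes them. The redundancy spent on the first step is
$\dim L^2$. Polynomials of degree $k$ give $\dim L^2=2k+1$, but $K$ is then
enormous. Our key construction keeps both quantities small.

\begin{theorem}\label{teo:locator}
There is a numerical constant $C_0\ge1$ such that for all integers $k\ge0$,
$0\le r<s$ and $m\ge2k+s$, there is a $(k,r,K)$-locator space
$L\subset\R^m$ with
\[
\dim L^2\le2k+s,\qquad K=\Big(\frac{2m}{r+1}\Big)^{C_0m/s}.
\]
Its construction is deterministic, and a spanning set can be computed to
$P$ bits in time polynomial in $m$ and $P$.
\end{theorem}

Let $\tail_k(w)$ be the $\ell_1$ norm of $w$ after its $k$ largest entries
in magnitude have been deleted. Here is the main result.

\begin{theorem}\label{teo:main}
Suppose $s=m-n-2k\ge1$, and put $\kappa=(2m/s)^{Cm/s}$, where $C$ is a
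numerical constant. There are a matrix $A\in\R^{m\times n}$ with
orthonormal columns, a subspace $L$ and a radius $K$ such that the decoder
\eqref{eq:minimax}--\eqref{eq:LP} obeys
\begin{equation}\label{eq:main1}
\|\hat x-x\|_2\le\kappa\,\frac{\tail_k(y-Ax)}{\sqrt m}
\qquad\text{for all }y\in\R^m,\ x\in\R^n .
\end{equation}
In the model \eqref{eq:model}, it therefore has amplification $\kappa$, and
\begin{equation}\label{eq:main2}
\|\hat x-x\|_2\le\kappa\,\|P_{V^\perp}z\|_2+\|\xI-x\|_2 .
\end{equation}
The only random ingredient of the construction is a uniformly distributed
subspace of codimension $\lfloor s/4\rfloor$. It succeeds with probability
at least $1-e^{-\gamma s}$, for a numerical constant $\gamma>0$.
\end{theorem}

Take $m=2n$, for example. The theorem gives an estimate of the type
\eqref{eq:CR} for any fraction of errors below $1/4$. In the limit of large
$m$, $\ell_1$ minimization cannot pass $1/6$ with any matrix, and nothing
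can pass $1/4$. For stochastic noise the error is within a constant factor
of the ideal mean squared error $n\sigma^2$.

\begin{corollary}\label{cor:gauss}
Fix $R\in(0,1)$ and $\rho<(1-R)/2$. Let $n=\lfloor Rm\rfloor\ge1$ and
$k\le\rho m$, and let $z$ have i.i.d.\ $N(0,\sigma^2)$ entries. With
probability at least $1-e^{-m}$, the code and decoder of Theorem
\ref{teo:main} obey
\[
\|\hat x-x\|_2^2\le C(R,\rho)\,n\sigma^2
\]
simultaneously for all $x$ and all $k$-sparse $e$, even those depending on
$z$.
\end{corollary}

There is also a version for compressed sensing. Let the columns of $Q$ be
an orthonormal basis of $V^\perp$.

\begin{corollary}\label{cor:cs}
For every $w\in\R^m$ and $\xi\in\R^{2k+s}$, the decoder yields from the
$2k+s$ measurements $Q^*w+\xi$ a vector $\hat w$ with
\[
\|\hat w-w\|_2\le\kappa\,\tail_k(w)/\sqrt m+(\kappa+1)\|\xi\|_2 .
\]
\end{corollary}

When $k$ is proportional to $m$, this is uniform, stable, polynomial-time
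recovery from $(2+\eps)k$ measurements, for any fixed $\eps>0$.

\section{Decoding with Explicit Codes}
\label{sec:explicit}

The random subspace in Theorem \ref{teo:main} serves only to make
\eqref{eq:LP} correct a small number of errors. Known deterministic
subspaces can take its place. We call a code \emph{explicit} if it is built
from the space of Theorem \ref{teo:locator} and a parity-check matrix
computed in deterministic polynomial time.

\begin{theorem}\label{teo:explicit}
Fix $\eps>0$ and suppose $s\ge\eps m$.
\begin{enumerate}
\item[(i)] There is an explicit code for which the decoder
\eqref{eq:minimax}--\eqref{eq:LP} obeys
\[
\|A(\hat x-x)\|_1\le C(\eps)\,\tail_k(y-Ax)\qquad\text{for all }y,\ x.
\]
\item[(ii)] For large $m$, there is an explicit code obeying
\eqref{eq:main1} with $\kappa=(\log m)^{C(\eps)\log\log\log m}$.
\end{enumerate}
\end{theorem}

Part (i) reaches the optimal fraction of errors with a constant loss and no
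randomness at all. The loss in (ii) comes from a known obstacle. Taking
$y=0$ in \eqref{eq:main1}, first with $x=0$ and then with arbitrary $x$,
gives $\|v\|_2\le\kappa\|v\|_1/\sqrt m$ on $V$. An explicit code with
constant $\kappa$ would thus be an explicit Euclidean section of $\ell_1^m$
of proportional dimension, and finding one is a long-standing open problem
\cite{GLR,Bha}. Conversely, our proof turns any explicit section with
constant distortion and codimension at most $s/4$ into such a code.

\section{Limits of Stable Decoding}
\label{sec:limits}

Some dependence on $m/s$ is unavoidable, however much computation is
allowed.

\begin{theorem}\label{teo:lower}
Let $n,k\ge1$. If some matrix with orthonormal columns and some decoder
have amplification $\kappa$, then $s\ge0$ and
\[
\kappa\ge\sqrt{\frac{m}{2s+2}} .
\]
\end{theorem}

Together, Theorems \ref{teo:main} and \ref{teo:lower} settle when stable
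decoding is possible. Along any sequence of parameters with $m\to\infty$
and $n,k\ge1$, \emph{bounded amplification is achievable for large $m$ if
and only if $\liminf s/m>0$, and in that case it is achieved by convex
programming.}

\section{Proofs}
\label{sec:proofs}

We first deduce the decoding theorems from Theorem \ref{teo:locator}, then
construct the locator spaces, and finish with the lower bound. The letter
$C$ denotes numerical constants whose value may change from line to line.
Norms of matrices are spectral norms.

\subsection{Preliminaries}

Say that a subspace $V_0\subset\R^m$ \emph{corrects $r$ errors} if
\begin{equation}\label{eq:nsp}
w-w'\in V_0\ \text{ and }\ \|w'\|_1\le\|w\|_1
\quad\Longrightarrow\quad \|w-w'\|_1\le6\tail_r(w).
\end{equation}
Say that it has \emph{distortion} at most $\Lambda$ if
$\|v\|_2\le\Lambda\|v\|_1/\sqrt m$ for all $v\in V_0$. The next lemma is
standard \cite{KT}.

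\begin{lemma}\label{lem:nsp}
A subspace of distortion at most $\Lambda$ corrects
$r=\lfloor m/(9\Lambda^2)\rfloor$ errors.
\end{lemma}
\begin{proof}
Let $v=w'-w$ and let $S$ index the $r$ largest entries of $w$. Then
$\|v_S\|_1\le\sqrt r\|v\|_2\le\|v\|_1/3$. The inequality
$\|w+v\|_1\le\|w\|_1$ gives $\|v\|_1-2\|v_S\|_1\le2\|w_{S^c}\|_1$.
\end{proof}

We use the following published results.
\begin{enumerate}
\item[(F1)] For $1\le c<m$, a uniformly random subspace of codimension $c$
has distortion at most $C\sqrt{(m/c)\log(em/c)}$ with probability at least
$1-e^{-\gamma c}$ (Kashin, Garnaev and Gluskin; see \cite[Ch.~10]{FR}).
\item[(F2)] For $\eta>0$ and large $m$, a subspace of codimension at most
$\eta m$ and distortion $(\eta^{-1}\log\log m)^{O(\log\log m)}$ can be
constructed in deterministic polynomial time \cite[Theorem 1.1]{GLR}.
\item[(F3)] For $\eta>0$ there are $\delta>0$ and $D$ such that, for large
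$m$, one can construct in deterministic polynomial time a bipartite graph
with $m$ left vertices of degree $D$ and at most $\eta m$ right vertices, in
which each left set $S$ with $|S|\le2\delta m$ has at least $\frac78D|S|$
neighbors \cite{CRVW}. The kernel of its adjacency matrix corrects
$\lfloor\delta m\rfloor$ errors \cite[Theorem 3]{BGIKS}.
\item[(F4)] For every large $N$, a $4$-regular graph on $N$ vertices with
second eigenvalue at most $3.6$ can be constructed in deterministic
polynomial time \cite[Theorem 1.3]{Alon}.
\end{enumerate}

\subsection{The decoder}

\begin{lemma}\label{lem:decoder}
Let $s=m-n-2k\ge1$. Suppose $V_0$ has codimension at most $s/4$ and corrects
$r$ errors, where $0\le r<s/2$. Put $K=(2m/(r+1))^{2C_0m/s}$, and let $L$
be given by Theorem \ref{teo:locator} with $k+\lfloor s/8\rfloor$ and
$\lceil s/2\rceil$ in place of $k$ and $s$. Then $V_0\cap(L^2)^\perp$ has
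dimension at least $n$. If the columns of $A$ are orthonormal vectors in
this space, then for all $y$ and $x$,
\begin{equation}\label{eq:l1}
\|A(\hat x-x)\|_1\le48\,\frac ms\,K^2\tail_k(y-Ax).
\end{equation}
\end{lemma}

\begin{proof}
The codimension is at most
$2k+2\lfloor s/8\rfloor+\lceil s/2\rceil+\lfloor s/4\rfloor\le2k+s=m-n$.
Put $w=y-Ax$, and let $S$ index its $k+\lfloor s/8\rfloor$ largest entries.
Then
\[
\eta:=\max_{j\notin S}|w_j|\le\frac{\tail_k(w)}{\lfloor s/8\rfloor+1}
\le\frac8s\tail_k(w).
\]
Let $i$ be an index for which some $g^\star\in L$ obeys \eqref{eq:locator}.
Since $Ax\perp L^2$, every $h\in\cK_i$ satisfies
\[
\Big|\sum_jy_jg^\star_jh_j-w_i\Big|
=\Big|\sum_{j\notin S\cup\{i\}}w_jg^\star_jh_j\Big|\le K^2\eta .
\]
Choosing $g=g^\star$ in \eqref{eq:minimax} shows that
$\hat e_i\le w_i+K^2\eta$. Choosing $h=g^\star$ in the inner maximum shows
that $\hat e_i\ge w_i-K^2\eta$. This applies to all but $r$ indices, so
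$\tail_r(w-\hat e)\le mK^2\eta$.

The vectors $w-\hat e=y-\hat e-Ax$ and $y-\hat e-A\hat x$ differ by an
element of $V_0$, and by \eqref{eq:LP} the second has no larger $\ell_1$
norm than the first. Now \eqref{eq:nsp} gives \eqref{eq:l1}.
\end{proof}

\subsubsection{Proofs of Theorems \ref{teo:main} and \ref{teo:explicit}}

Suppose $V_0$ has codimension at most $s/4$ and distortion at most
$\Lambda$, where $\Lambda\ge m/s$. Lemma \ref{lem:nsp} supplies $r\le s/9$
with $2m/(r+1)\le18\Lambda^2$. Since
$\|\hat x-x\|_2\le\Lambda\|A(\hat x-x)\|_1/\sqrt m$, Lemma
\ref{lem:decoder} gives \eqref{eq:main1} with the constant
\begin{equation}\label{eq:kappa}
48\,\Lambda\,\frac ms\,(18\Lambda^2)^{4C_0m/s}\le(2\Lambda)^{Cm/s}.
\end{equation}
By (F1), a random subspace of codimension $\lfloor s/4\rfloor$ allows
$\Lambda=Cm/s$ with the stated probability. (If $s<4$, then $V_0=\R^m$ has
distortion $\sqrt m\le3m/s$.) This proves \eqref{eq:main1}.

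In the model \eqref{eq:model} we have
$\tail_k(y-Ax)\le\|z\|_1\le\sqrt m\|z\|_2$, so the amplification is at most
$\kappa$. Moreover $y-A\xI=e+P_{V^\perp}z$. Applying \eqref{eq:main1} with
$\xI$ in place of $x$ gives $\|\hat x-\xI\|_2\le\kappa\|P_{V^\perp}z\|_2$,
and \eqref{eq:main2} follows.

For Theorem \ref{teo:explicit}(ii), use (F2) with $\eta=\eps/4$ in
\eqref{eq:kappa}. For part (i), use (F3) with $\eta=\eps/4$, decrease
$\delta$ so that $\delta<\eps/2$, and apply Lemma \ref{lem:decoder} with
$r=\lfloor\delta m\rfloor$. If $m$ is bounded in terms of $\eps$, take
$V_0=\R^m$ and $r=0$ instead. \qed

\subsubsection{Proofs of Corollaries \ref{cor:gauss} and \ref{cor:cs}}

In Corollary \ref{cor:gauss}, $s\ge(1-R-2\rho)m$, so $\kappa$ is bounded in
terms of $R$ and $\rho$. Also $m\le2n/R$, and $\|z\|_2^2\le5m\sigma^2$ with
probability at least $1-e^{-m}$ \cite[Lemma 1]{LM}. The claim follows from
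$\|\hat x-x\|_2\le\kappa\|z\|_2$.

For Corollary \ref{cor:cs}, decode $y=Q(Q^*w+\xi)$ and put
$\hat w=y-A\hat x$. With $x=-A^*w$ we have $y-Ax=w+Q\xi$, and so
$\hat w-w=Q\xi+A(x-\hat x)$. Apply \eqref{eq:main1} and
$\tail_k(w+Q\xi)\le\tail_k(w)+\sqrt m\|\xi\|_2$. \qed

\subsection{The locator spaces}

We replace polynomials by functions on a Riemann surface with $N$ sheets,
where $N$ is proportional to $s$. Each sheet carries only about $m/N$
coordinates, so interpolation within a sheet has bounded cost. The sheets
are joined along an expander, and this forces a function to have comparable
size on most of them.

\subsubsection{The surface}

Fix $N\ge1$. Take the graph in (F4), or a path if $N$ is small, and color
its edges greedily with seven colors. Each color class is a matching and
defines an involution $\pi_\alpha$ of $\{1,\dots,N\}$, which fixes the
unmatched vertices. For every $\phi\in\R^N$ with mean $\bar\phi$,
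\begin{equation}\label{eq:gap}
\sum_\nu(\phi_\nu-\bar\phi)^2\le
C\sum_{\alpha=1}^7\sum_\nu(\phi_\nu-\phi_{\pi_\alpha\nu})^2 .
\end{equation}
Put $\tau=1/100$ and
\[
c_\alpha=10\alpha,\qquad I_\alpha=[c_\alpha-\tau,c_\alpha+\tau],\qquad
D_\alpha=\{\zeta\in\C:|\zeta-c_\alpha|\le2\},\qquad
\Omega=\C\setminus\textstyle\bigcup_\alpha I_\alpha .
\]
Cut $N$ copies of the Riemann sphere along the slits $I_\alpha$, and glue
the upper bank of $I_\alpha$ on sheet $\nu$ to its lower bank on sheet
$\pi_\alpha\nu$. The result is a compact Riemann surface $X$. We write a
function on $X$ as a vector $F=(F_\nu)$ of $N$ functions on $\Omega$.

Let $\cO_a$ be the real vector space of functions that are holomorphic on
$X$ away from the points at infinity and satisfy $F(\zeta)=O(|\zeta|^a)$ at
infinity and $F(\bar\zeta)=\overline{F(\zeta)}$. Under the entrywise
product,
\[
\cO_a\cdot\cO_{a'}\subset\cO_{a+a'} .
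\]

These spaces can be described concretely. Identify $\pi_\alpha$ with its
permutation matrix, which is symmetric, and put
$\Pi_\alpha^\pm=(I\pm\pi_\alpha)/2$. Let $\rho_\alpha(\zeta)$ be the branch
of $\sqrt{(\zeta-c_\alpha)^2-\tau^2}$ that is holomorphic off $I_\alpha$ and
asymptotic to $\zeta$. Two sheets exchanged by $\pi_\alpha$ form, over
$D_\alpha$, the Riemann surface of $\rho_\alpha$. Its holomorphic functions
are $f_1(\zeta)+\rho_\alpha f_2(\zeta)$ with $f_1,f_2$ holomorphic. Hence:
\begin{equation}\label{eq:criterion}
\begin{gathered}
\text{a vector $F$ holomorphic on $\Omega$ is holomorphic on $X$ over
$I_\alpha$ if and only if}\\
\text{$\Pi_\alpha^+F$ and $\rho_\alpha^{-1}\Pi_\alpha^-F$ extend
holomorphically across $I_\alpha$.}
\end{gathered}
\end{equation}
Define the symmetric matrix functions
\[
G_\alpha=\Pi_\alpha^++\frac{\rho_\alpha}{\zeta-c_\alpha-\tau}\,\Pi_\alpha^-,
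\qquad\text{so that}\qquad
G_\alpha^{-1}=\Pi_\alpha^++\frac{\rho_\alpha}{\zeta-c_\alpha+\tau}\,\Pi_\alpha^- .
\]
The next lemma is proved in the Appendix. Its point is that the bounds do
not depend on $N$.

\begin{lemma}\label{lem:Phi}
There is a holomorphic map $\Phi:\Omega\to GL_N(\C)$ with
$\Phi(\bar\zeta)=\overline{\Phi(\zeta)}$ such that
\begin{enumerate}
\item[(a)] $\|\Phi-I\|\le1/3$ outside the discs $D_\alpha$;
\item[(b)] $\Phi=G_\alpha H_\alpha$ on $D_\alpha\setminus I_\alpha$, where
$H_\alpha$ is holomorphic inside $D_\alpha$ and $\|H_\alpha-I\|\le1/3$.
\end{enumerate}
For rational $t\in[0,1]$, $\Phi(t)$ can be computed to $P$ bits in time
polynomial in $N$, $P$ and the length of $t$.
\end{lemma}

Let $\cP_b$ be the space of polynomials of degree less than $b$ with
coefficients in $\R^N$. Put
\[
q_\pm(\zeta)=\prod_{\alpha=1}^7(\zeta-c_\alpha\mp\tau),\qquad
\Psi=q_+\Phi,\qquad\tilde\Psi=q_-(\Phi^{-1})^{\mathsf T}.
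\]
Then
\begin{equation}\label{eq:spaces}
\Psi\cP_b\subset\cO_{b+6},\qquad\tilde\Psi\cP_b\subset\cO_{b+6},\qquad
\cO_a\subset\Phi\cP_{a+1}.
\end{equation}
Indeed, on $D_\alpha$ we have $\Psi=q_+G_\alpha H_\alpha$ and
$\tilde\Psi=q_-G_\alpha^{-1}(H_\alpha^{-1})^{\mathsf T}$. The factors
$q_\pm$ cancel the denominators in $G_\alpha^{\pm1}$, so
\eqref{eq:criterion} gives the first two inclusions. If $F\in\cO_a$, then
on $D_\alpha$
\[
\Phi^{-1}F=H_\alpha^{-1}\big(\Pi_\alpha^+F+
(\zeta-c_\alpha-\tau)\rho_\alpha^{-1}\Pi_\alpha^-F\big).
\]
Thus $\Phi^{-1}F$ is entire, real on the real axis and $O(|\zeta|^a)$,
which gives the third.

\subsubsection{A product inequality}

Let $\mu$ be the probability measure on $X$ whose density on each sheet,
with respect to area in the plane, is $(\pi N)^{-1}(1+|\zeta|^2)^{-2}$.
Write $\int_X$ for the area integral summed over the sheets.

\begin{lemma}\label{lem:poincare}
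There is a numerical constant $C_1\ge1$ such that
$\Var_\mu(\psi)\le\frac{C_1}N\int_X|\nabla\psi|^2$ for every smooth real
function $\psi$ on $X$.
\end{lemma}

\begin{proof}
The real axis divides sheet $\nu$ into two hemispheres. Let $\phi_\nu^\pm$
be the means of $\psi$ on them with respect to $\mu$, and let
$\mathcal E_\nu^\pm$ be its Dirichlet integrals there. These integrals are
conformally invariant. By the Poincar\'e inequality on a hemisphere, the
variance of $\psi$ on each of them is at most $C\mathcal E_\nu^\pm$. By the
trace inequality, the average of its boundary values over any of the eight
fixed intervals $[0,1],I_1,\dots,I_7$ differs from $\phi_\nu^\pm$ by at most
$C(\mathcal E_\nu^\pm)^{1/2}$. Boundary values agree wherever two
hemispheres are glued, so
\[
(\phi_\nu^+-\phi_\nu^-)^2\le C(\mathcal E_\nu^++\mathcal E_\nu^-),\qquad
(\phi_\nu^+-\phi_{\pi_\alpha\nu}^-)^2\le
C(\mathcal E_\nu^++\mathcal E_{\pi_\alpha\nu}^-).
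\]
Applying \eqref{eq:gap} to $\phi^+$, whose mean we call $\bar\phi$, gives
$\sum_{\nu,\pm}(\phi_\nu^\pm-\bar\phi)^2\le C\int_X|\nabla\psi|^2$. Add the
variances on the $2N$ hemispheres and divide by $2N$.
\end{proof}

Fix an integer $d\ge1$ and put $\beta=1/(2\pi C_1d)$. For $F\in\cO_a$ define
\[
|F|_a=\frac{|F|}{(1+|\zeta|^2)^{a/2}},\qquad
[F]_a=\Big(\int|F|_a^\beta\,d\mu\Big)^{1/\beta},
\]
where $|F|$ is the pointwise modulus on $X$. The next lemma is an analogue
of Gelfond's inequality for products of polynomials, uniform in the number
of sheets.

\begin{lemma}\label{lem:product}
If $F\in\cO_a$, $F'\in\cO_{a'}$ and $a+a'\le d$, then
$[F]_a\,[F']_{a'}\le4^{1/\beta}\,[FF']_{a+a'}$.
\end{lemma}

\begin{proof}
For $\delta>0$, the functions $f=\log(|F|_a^2+\delta)$ and
$\psi=e^{\beta f/4}$ are smooth on all of $X$. On each sheet,
\[
f=\log\big(|F|^2+\delta(1+|\zeta|^2)^a\big)-a\log(1+|\zeta|^2).
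\]
The first term is subharmonic, being the logarithm of a sum of squared
moduli of holomorphic functions. Hence $\Delta f\ge-4a(1+|\zeta|^2)^{-2}$.
Green's formula on the closed surface $X$ gives
\[
\int_X|\nabla\psi|^2=\frac\beta8\int_X\nabla(\psi^2)\cdot\nabla f
=-\frac\beta8\int_X\psi^2\Delta f\le\frac{\pi\beta aN}2\int\psi^2\,d\mu .
\]
By Lemma \ref{lem:poincare} and the choice of $\beta$,
$\Var_\mu(\psi)\le\frac14\int\psi^2d\mu$. Letting $\delta\to0$, we obtain
this for $\psi=|F|_a^{\beta/2}$, and likewise for
$\chi=|F'|_{a'}^{\beta/2}$. With norms taken in $L^2(\mu)$, it follows that
$\int\psi\,d\mu\ge\frac{\sqrt3}2\|\psi\|$ and
$\int\chi\,d\mu\ge\frac{\sqrt3}2\|\chi\|$. Therefore
\[
\|\psi\chi\|\ge\int\psi\chi\,d\mu\ge
\int\psi\,d\mu\int\chi\,d\mu-\sqrt{\Var_\mu(\psi)\Var_\mu(\chi)}
\ge\tfrac12\|\psi\|\,\|\chi\| .
\]
Raise both sides to the power $2/\beta$.
\end{proof}

\subsubsection{Sampling}

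Let $t_j=j/d$ for $1\le j\le d$, let $M=dN$, and write
$\ev F=(F_\nu(t_j))_{\nu,j}\in\R^M$. The products
$\lambda_j=\prod_{l\ne j}(t_j-t_l)$ satisfy
\begin{equation}\label{eq:nodes}
(2e)^{-d}\le|\lambda_j|=\frac{(j-1)!\,(d-j)!}{d^{d-1}}\le1 .
\end{equation}

\begin{lemma}\label{lem:sampling}
Let $F\in\cO_a$ with $a<d$.
\begin{enumerate}
\item[(a)] If at least $h$ entries of $\ev F$ have magnitude at least
$\theta$, then $[F]_a\ge\theta\,(h/(56M))^{1/\beta}$.
\item[(b)] $[F]_a\le C^d\,\|\ev F\|_2/\sqrt N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $|F_\nu|^\beta$ is subharmonic near the disc
$|\zeta|\le2$, on which $1+|\zeta|^2\le5$. Since $a\beta\le1$, the mean
value inequality on $|\zeta-t_j|\le1$ gives
\[
|F_\nu(t_j)|^\beta\le\frac{5^{5/2}}\pi\int_{|\zeta|\le2}
\frac{|F_\nu|_a^\beta}{(1+|\zeta|^2)^2}.
\]
Summing over $\nu$ and $j$ yields $h\theta^\beta\le56M[F]_a^\beta$.

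(b) By \eqref{eq:spaces}, $F=\Phi p$ with $\deg p\le a<d$, and
$\|p(t_j)\|_2\le\frac32\|F(t_j)\|_2$ by Lemma \ref{lem:Phi}(a). Lagrange
interpolation and \eqref{eq:nodes} bound $\|p\|_2$ by $C^d\|\ev F\|_2$ on
the unit circle. The same bound then holds for each coefficient of $p$, so
\[
\|p(\zeta)\|_2\le C^d(1+|\zeta|^2)^{a/2}\|\ev F\|_2\qquad(\zeta\in\C).
\]
Lemma \ref{lem:Phi} shows that
$\|\Phi(\zeta)\|^2\le C\big(1+\sum_\alpha|\zeta-c_\alpha-\tau|^{-1}\big)$,
which is integrable against $(1+|\zeta|^2)^{-2}$. Hence
$[F]_a^2\le\int|F|_a^2\,d\mu\le C^d\|\ev F\|_2^2/N$.
\end{proof}

\subsubsection{Proof of Theorem \ref{teo:locator}}

Suppose first that $s<50$. Let $L$ consist of the values at $1,\dots,m$ of
the polynomials of degree at most $k$. Then $\dim L^2\le2k+1$. The vector
$g_j=\prod_{l\in S\setminus\{i\}}(j-l)/(i-l)$ has the values required in
\eqref{eq:locator}, and $\|g\|_2\le m^{k+1}\le m^m$. Since
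$2m/(r+1)\ge\max(2,m/25)$, we have $m\le(2m/(r+1))^6$, and any $C_0\ge300$
will do.

Now let $s\ge50$, and set
\[
N=\lfloor s/50\rfloor,\qquad d=\lceil m/N\rceil,\qquad
b=\lceil k/N\rceil+16,\qquad L=\ev(\Psi\cP_b)\subset\R^M .
\]
Then $b<d\le200m/s$ and $m\le M\le2m$. It suffices to prove both claims in
$\R^M$, because deleting $M-m$ coordinates preserves them. By
\eqref{eq:spaces}, $L^2\subset\ev(\cO_{2b+12})$, and so
\[
\dim L^2\le(2b+13)N\le2k+47N\le2k+s .
\]
The computability of $L$ follows from Lemma \ref{lem:Phi}.

We also need to know $L^\perp$. Put
$\omega_j=(q_+(t_j)q_-(t_j)\lambda_j)^{-1}$, so that
$C^{-d}\le|\omega_j|\le C^d$. For $p\in\cP_b$ and $\tilde p\in\cP_{d-b}$,
\[
\sum_j\omega_j\big\langle\tilde\Psi(t_j)\tilde p(t_j),\Psi(t_j)p(t_j)\big\rangle
=\sum_j\frac{\langle\tilde p(t_j),p(t_j)\rangle}{\lambda_j}=0,
\]
because the middle sum is the coefficient of $\zeta^{d-1}$ in a polynomial
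of degree at most $d-2$. The matrices $\Psi(t_j)$ and $\tilde\Psi(t_j)$ are
invertible, so $\ev$ is injective on $\Psi\cP_b$ and on
$\tilde\Psi\cP_{d-b}$. Counting dimensions, we find that every
$u\in L^\perp$ has the form
\begin{equation}\label{eq:dual}
u_{\nu,j}=\omega_jU_\nu(t_j)\qquad\text{with }\
U\in\tilde\Psi\cP_{d-b}\subset\cO_{d-b+6}.
\end{equation}

Suppose that $L$ is not a $(k,r,K)$-locator space. Then there are a set $S$
with $|S|\le k$ and a set $J$ of $\min(r+1,N)$ indices, none of which admits
a vector as in \eqref{eq:locator}. Put $T=S\cup J$. We shall find two
functions that are both large while their product is small.

\medskip\noindent\emph{Step 1: a function that is small off $T$.}
Fix $i\in J$, let $B$ be the complement of $S\cup\{i\}$, and let $W$ be the
space of $g\in L$ vanishing on $S\setminus\{i\}$. Every $g\in W$ obeys
$K|g_i|\le\|g\|_2$. As $K\ge2$, this implies $|g_i|\le2\|g_B\|_2/K$. So there
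is a vector $u_B$ of norm at most $2/K$ with $g_i+\langle u_B,g_B\rangle=0$
on $W$. A linear functional on $L$ that vanishes on $W$ is a combination of
the coordinates in $S\setminus\{i\}$. We thus obtain $u^{(i)}\in L^\perp$
with
\[
u^{(i)}_i=1,\qquad\|u^{(i)}_{T^c}\|_2\le2/K .
\]
Let $u=\sum_{i\in J}\xi_iu^{(i)}$ with independent random signs $\xi_i$. The
expectation of $\|u_{T^c}\|_2^2$ is at most $4|J|/K^2$, so this quantity
exceeds $16|J|/K^2$ with probability at most $1/4$. Conditioning on the
other signs shows that $|u_i|\ge1$ with probability at least $1/2$, for each
$i\in J$. Hence, with probability at least $1/3$, this holds for at least
$|J|/4$ indices. Fix signs for which both conclusions hold, and take $U$ as
in \eqref{eq:dual}. By Lemma \ref{lem:sampling}(a),
\begin{equation}\label{eq:U}
[U]_{d-b+6}\ge C^{-d}\Big(\frac{|J|}{224M}\Big)^{1/\beta},\qquad
\|(\ev U)_{T^c}\|_2\le C^d\,\frac{\sqrt{|J|}}K .
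\end{equation}

\medskip\noindent\emph{Step 2: a function that vanishes on $T$.}
The space $\ev(\Psi\cP_{b-14})$ has dimension at least $k+2N$, and
$|T|\le k+N$. Its vectors vanishing on $T$ therefore form a subspace of
dimension at least $N$. A vertex of the intersection of this subspace with
the cube $[-1,1]^M$ has at least $N$ entries equal to $\pm1$. So there is
$F\in\cO_{b-8}$ with
\begin{equation}\label{eq:F}
(\ev F)_T=0,\qquad\|\ev F\|_\infty\le1,\qquad
[F]_{b-8}\ge\Big(\frac N{56M}\Big)^{1/\beta},
\end{equation}
again by Lemma \ref{lem:sampling}(a).

\medskip\noindent\emph{Step 3: the product.}
We have $UF\in\cO_{d-2}$ and $\|\ev(UF)\|_2\le\|(\ev U)_{T^c}\|_2$. Lemmas
\ref{lem:product} and \ref{lem:sampling}(b), together with $|J|\le N$, give
\[
[U]_{d-b+6}\,[F]_{b-8}\le4^{1/\beta}[UF]_{d-2}\le C^d/K .
\]
Comparison with \eqref{eq:U} and \eqref{eq:F} yields
$K\le C^d(224M/|J|)^{2/\beta}$. Finally, $|J|\ge(r+1)/100$, $M\le2m$, and
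both $d$ and $1/\beta$ are at most $Cm/s$. Since $2m/(r+1)\ge2$, we conclude
that
\[
K\le\Big(\frac{2m}{r+1}\Big)^{Cm/s},
\]
where $C$ does not depend on $C_0$. This is a contradiction if $C_0>C$. \qed

\subsection{The lower bound}

We prove Theorem \ref{teo:lower}. Let $v=Ax$, and let $T$ be a set whose
complement is a disjoint union $S_1\cup S_2$ with $|S_1|,|S_2|\le k$. The
received word
\[
v_{S_1}+\tfrac12v_T=v-v_{S_2}-\tfrac12v_T
\]
can arise from either of the messages $0$ and $x$, with noise of norm
$\|v_T\|_2/2$. By the triangle inequality,
\begin{equation}\label{eq:twopoint}
\|v\|_2\le\kappa\|v_T\|_2\qquad\text{for all }v\in V\text{ and }|T|\ge n+s .
\end{equation}
If $s<0$, some nonzero $v$ vanishes on such a set $T$. Hence $s\ge0$.

Choose $v\ne0$ vanishing on $n-1$ coordinates. Let $T$ consist of these and
of the $s+1$ other coordinates where $|v|$ is smallest. Then
\eqref{eq:twopoint} gives $\kappa^2\ge(m-n+1)/(s+1)$.

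Next restrict $V$ to its first $m'=n+s+1\le m$ coordinates. The restriction
is injective by \eqref{eq:twopoint}, so the orthogonal projector $P$ onto
its image has trace $n$, and $P_{ii}\ge n/m'$ for some $i$. The $i$th column
of $P$ has squared norm $P_{ii}$, of which $P_{ii}(1-P_{ii})$ lies off the
$i$th coordinate. Apply \eqref{eq:twopoint} to the corresponding codeword,
with $T=\{1,\dots,m'\}\setminus\{i\}$. This gives
$\kappa^2\ge(n+s+1)/(s+1)$. Averaging the two bounds finishes the proof.
\qed

\section{Discussion}

The construction draws on several known ideas. Decoding through entrywise
products with a space of error locators is the principle of Pellikaan's
error-correcting pairs \cite{Pel}. Replacing the line by a curve, at a cost
in redundancy proportional to its genus, is the principle of algebraic
geometry codes; see \cite{CouR}. Over a finite field the curve is there to
supply more points, whereas here it supplies conditioning. Reducing the
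number of errors before a second code removes them follows Spielman
\cite{Spi}. Surfaces modeled on expanders go back to Buser \cite{Bus} and
Brooks \cite{Bro}. The way we use the Poincar\'e inequality is in the spirit
of Gromov and Milman \cite{GM}, and the Appendix is a small-norm
Riemann--Hilbert argument of a standard kind. What we believe to be new are
the minimax decoder, the locator spaces of Theorem \ref{teo:locator}, and
the resulting guarantees.

We have determined exactly when the amplification can be bounded, but not
its optimal size. Theorems \ref{teo:main} and \ref{teo:lower} leave it
between about $\sqrt{m/s}$ and $(2m/s)^{Cm/s}$. For comparison, the usual
union bound for a Gaussian code decoded by exhaustive search gives
$e^{Cm/s}$, which is smaller than our bound by a logarithm in the exponent.
We do not know whether exponential growth is necessary at a fixed rate. For
$s=0$ this is closely related to a conjecture of Balan and Wang \cite{BW},
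whose Gaussian case was recently settled in \cite{Shm}.

Our constants are large, and we make no claim about practical performance.
When the errors are few enough for \eqref{eq:CR} to apply, that estimate has
the better constant, especially at rates near one. It would be interesting
to know whether $(2+\eps)k$ measurements allow efficient uniform recovery
with an amplification polynomial in $m/k$.

\section{Appendix: Proof of Lemma \ref{lem:Phi}}

For $|\zeta-c_\alpha|\ge1$, the square of
$\rho_\alpha/(\zeta-c_\alpha-\tau)$ equals $1+2\tau/(\zeta-c_\alpha-\tau)$,
which is within $2/99$ of $1$. The function itself tends to $1$ at infinity,
so it is also within $2/99$ of $1$. Hence $\|G_\alpha-I\|\le2/99$ in that
region.

Consider the Banach space of tuples $H=(H_1,\dots,H_7)$, where $H_\alpha$ is
an $N\times N$ matrix function, continuous on $D_\alpha$ and holomorphic
inside, with $\|H\|=\max_\alpha\sup_{D_\alpha}\|H_\alpha\|$. Put
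$W_\alpha=(G_\alpha-I)H_\alpha$. For $\zeta$ at distance greater than $1$
from every $c_\alpha$, define
\[
(\mathcal CH)(\zeta)=\sum_{\alpha=1}^7\frac1{2\pi i}
\oint_{|w-c_\alpha|=1}\frac{W_\alpha(w)}{\zeta-w}\,dw .
\]
The $\alpha$th term is the part with negative powers of the Laurent series
of $W_\alpha$ about $c_\alpha$. The other terms are holomorphic on
$D_\alpha$. Therefore
\[
(\mathcal TH)_\alpha=\mathcal CH-W_\alpha,
\]
defined at first for $1<|\zeta-c_\alpha|\le2$, extends holomorphically to
the inside of $D_\alpha$. On the boundary of $D_\alpha$, each of its eight
terms has norm at most $\frac2{99}\|H\|$. By the maximum principle,
$\|\mathcal T\|\le16/99<1/4$.

The equation $H=I+\mathcal TH$ thus has a unique solution, and
$\|H-I\|\le1/3$. Set $\Phi=I+\mathcal CH$. On the annulus
$1<|\zeta-c_\alpha|\le2$ the equation reads
$\Phi=H_\alpha+W_\alpha=G_\alpha H_\alpha$. This formula extends $\Phi$ to
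$D_\alpha\setminus I_\alpha$ and proves (b). Outside the discs $D_\alpha$,
we have $\|\Phi-I\|\le7\cdot\frac2{99}\cdot\frac43<\frac13$, which is (a).
Together, (a) and (b) show that $\Phi$ is invertible on $\Omega$. The map
$H(\zeta)\mapsto\overline{H(\bar\zeta)}$ commutes with $\mathcal T$, so
uniqueness gives the symmetry of $\Phi$.

To compute $\Phi$, run $O(P)$ steps of the iteration
$H\mapsto I+\mathcal TH$ from $H=I$, keeping $O(P^2)$ Taylor coefficients
about each $c_\alpha$. For a polynomial input, these coefficients are given
by geometrically convergent series. The exact iterates are bounded by $4/3$
on the discs of radius $2$, so truncating one of them changes it by
$2^{-\Omega(P^2)}$ on the discs of radius $3/2$. On these smaller discs the
estimate above still gives $\|\mathcal T\|<1/4$, and truncation has norm
$O(P^2)$ by Cauchy's inequalities. The accumulated error is therefore
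$P^{O(P)}2^{-\Omega(P^2)}+4^{-\Omega(P)}$, which is below $2^{-P}$ for
suitable constants. \qed

\end{document}
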